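\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Localized perturbations of higher rank symmetric spaces]{Localized perturbations of higher rank symmetric spaces\\ have conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nonpositively curved symmetric space of rank at least two has no non-trivial compactly supported perturbation without conjugate points. Unless the space is the product of a line and a rank one space, the same is true for arbitrary complete perturbations supported in an acute cone.
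\end{abstract}

\maketitle

\section{Introduction}

The absence of conjugate points is a flexible condition in negative curvature, where it survives every small perturbation of the metric, and a very rigid one in zero curvature. On a torus it singles out the flat metrics, by the theorems of Hopf \cite{Hopf} and Burago-Ivanov \cite{BI}. On $\R^n$ it forbids any non-trivial change of the Euclidean metric inside a compact set (Green-Gulliver \cite{GG}, Croke \cite{Croke}), and Guillarmou-Mazzucchelli-Tzou \cite{GMT} extended this to changes that decay at infinity.

Symmetric spaces of higher rank lie between these two extremes: every geodesic is contained in a flat, but the directions transverse to the flats are negatively curved. Among nonpositively curved metrics, they are known to be rigid under compactly supported perturbations, see Ballmann-Gromov-Schroeder \cite{BGS} and Schroeder-Ziller \cite{SZ}. Among metrics without conjugate points, Croke-Kleiner \cite{CK} proved such a rigidity for the products $Y\times\R$. Their proof rests on the Euclidean factor, and to our knowledge the problem has remained open for the higher rank spaces that have none, such as $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$. We solve it here for all of them. We also show that in most cases the perturbation need not be compactly supported, nor small in any sense at infinity.

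All metrics are smooth. A \emph{flat plane} in $(X,g_0)$ is a totally geodesic isometric embedding $P:\R^2\to X$.

\begin{theorem}\label{t:compact}
Let $(X,g_0)$ be a complete simply connected Riemannian manifold of dimension at least $3$, without focal points, in which every geodesic is contained in a flat plane. Let $g$ be a metric on $X$ without conjugate points that is equal to $g_0$ outside a compact set. Then $\Psi^*g=g_0$ for some compactly supported diffeomorphism $\Psi$ of $X$.
\end{theorem}

The theorem applies to every non-trivial product of complete simply connected manifolds without focal points, and to every nonpositively curved symmetric space of rank at least $2$, with the exception of $\R^2$, which is covered by \cite{GG}.

Now let $(X,g_0)$ be a simply connected symmetric space of nonpositive curvature and dimension at least $2$, possibly with a Euclidean factor. We denote by $r$ the distance from a base point. By an \emph{acute cone} we mean a set of the form
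\begin{equation}\label{e:cone}
\big\{x\in X\ \big|\ b(x)\leq c-\delta\, r(x)\big\},
\end{equation}
where $b$ is a Busemann function, $c\in\R$ and $0<\delta\leq1$. In $\R^n$ this set is asymptotic to a round cone of half-aperture $\arccos\delta<\pi/2$. For $\delta=0$ it would be a horoball. We call $X$ \emph{exceptional} if it has rank one, or if $X=\R\times Y$ with $Y$ of rank one (we allow $Y=\R$). Thus $X$ is non-exceptional exactly when it has rank at least $3$, or has rank $2$ and no Euclidean factor. Our main result determines the spaces that are rigid under perturbations supported in acute cones.

\begin{theorem}\label{t:main}
Let $(X,g_0)$ be a non-exceptional symmetric space, and let $g$ be a complete metric on $X$ without conjugate points that is equal to $g_0$ outside an acute cone. Then $\Psi^*g=g_0$ for some diffeomorphism $\Psi$ of $X$. This assertion is false for every exceptional space.
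\end{theorem}

Inside the cone, no bound on the curvature, on the volume growth or on the size of $g-g_0$ is assumed. For this reason the statement appears to be new even in the Euclidean case.

\begin{corollary}\label{c:euclid}
Let $n\geq3$. A complete metric on $\R^n$ without conjugate points that is Euclidean outside a closed convex set containing no line is flat.
\end{corollary}

The corollary fails for $n=2$, and for half-spaces in any dimension (Section~\ref{s:exceptional}). In particular $\delta=0$ cannot be allowed in general. We do not decide whether it can be allowed for spaces without Euclidean factor, and we do not treat perturbations that merely decay at infinity.

The proofs consist of three steps. We write $d_g$ and $d_0$ for the distances of $g$ and $g_0$.

\vspace{5pt}

\noindent\emph{Step 1}. Suppose that a line of $g_0$ lies in a flat plane which meets the perturbation in a compact set. A distant parallel line is then a geodesic of $g$, hence is minimizing, and a detour through it costs nothing when spread over a long time. This gives $d_g\geq d_0$ across the perturbation. For a compactly supported perturbation, the same detour gives $d_g\leq d_0$.

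\vspace{5pt}

\noindent\emph{Step 2}. When the support is unbounded, a geodesic of $g$ may be deflected in such a way that a single detour is no longer free. We compare it with \emph{two} detours, on opposite sides, inside a flat joining its endpoints at infinity. Busemann functions are affine on that flat, so the deflection cancels from the average of the two costs. It follows that being undeflected is an open condition. Sliding a line out of the cone, we deduce that $g$ and $g_0$ have the same scattering.

\vspace{5pt}

\noindent\emph{Step 3}. We sweep the cone by strictly convex hypersurfaces that cut off compact pieces of it. On each piece, equality of the scattering data produces an isometry, and these isometries fit together.

\vspace{5pt}

The idea that minimizing geodesics and distant parallel lines force trivial scattering is due to Croke \cite[Section~6]{Croke}, and Step~1 follows the form it takes in \cite[Section~4]{GMT}. Those works continue with a comparison of volumes. We use instead the boundary and lens rigidity theorems of Stefanov-Uhlmann-Vasy \cite{SUV}, which are the analytic input of Step~3. Theorem~\ref{t:compact} is a direct combination of these two ingredients. The new argument is Step~2.

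We end with some related results. Schroeder-Ziller \cite{SZ} proved a continuation property for symmetric spaces of rank at least $3$ under a curvature bound. In nonpositive curvature one can use the flat strip theorem, which fails without conjugate points \cite{Burns}. The two classes differ even topologically, since there is a closed $3$-manifold that carries a metric without conjugate points and none of nonpositive curvature \cite{OAI}. In dimension $2$, the Euclidean plane is characterized among planes without conjugate points by its area growth (Bangert-Emmerich \cite{BE}) and by the parallel postulate (Chen-Ge \cite{CG}). The approach to boundary rigidity through volumes is surveyed in \cite{Ivanov}. Finally, Corollary~\ref{c:euclid} contrasts with the situation for scalar curvature, where Carlotto-Schoen \cite{CS} constructed non-flat scalar-flat metrics that are Euclidean outside a cone.

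\section{Geometric background}\label{s:background}

\subsection{Detours in a flat plane}
Throughout the paper, $X$ is simply connected, and $g_0$ and $g$ are complete metrics on $X$ without conjugate points. For each of them, any two distinct points are joined by a unique geodesic, which depends smoothly on its endpoints, and every geodesic is minimizing. We denote by $S$ the support of $g-g_0$. The words \emph{line}, \emph{ray} and \emph{segment} always refer to unit-speed geodesics of $g_0$. We topologize the set of lines by identifying $\sigma$ with $\dot\sigma(0)$.

\begin{lemma}\label{l:detour}
Let $P$ be a flat plane with $P^{-1}(S)\subset(-L,L)^2$, and set $\sigma(t)=P(t,0)$.
\begin{itemize}
\item[(i)] If $-L\leq t_1<t_2\leq L$ and $\sigma(t)\notin S$ for all $t\notin(t_1,t_2)$, then
\[d_g(\sigma(t_1),\sigma(t_2))\geq t_2-t_1.\]
\item[(ii)] If $T_1,T_2\geq T>L$, then
\[d_g(\sigma(-T_1),\sigma(T_2))\leq T_1+T_2+\frac{L^2}{T-L}.\]
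\end{itemize}
\end{lemma}

\begin{proof}
Curves that avoid $S$ have the same length for both metrics, and $\sqrt{a^2+L^2}\leq a+L^2/(2a)$ for $a>0$. Point (ii) follows by measuring the broken line with vertices $P(-T_1,0)$, $P(-L,L)$, $P(L,L)$, $P(T_2,0)$.

As for (i), the line $t\mapsto P(t,L)$ avoids $S$, and is therefore a minimizing geodesic of $g$. We apply the triangle inequality to the points
\[P(-T,L),\quad \sigma(-L),\quad \sigma(t_1),\quad \sigma(t_2),\quad \sigma(L),\quad P(T,L),\]
and obtain
\[
2T\leq 2(T-L)+\frac{L^2}{T-L}+\big(2L-(t_2-t_1)\big)+d_g(\sigma(t_1),\sigma(t_2)).
\]
It remains to let $T\to\infty$.
\end{proof}

\subsection{Flats in symmetric spaces}\label{s:flats}
In this subsection $(X,g_0)$ is a symmetric space of nonpositive curvature. The facts recalled below can be found in \cite{Eberlein,Helgason}. We write $X=\R^l\times X'$ with $X'$ of noncompact type, and denote by $G$ the identity component of the isometry group of $X'$, acting trivially on $\R^l$.

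Every line is contained in a maximal flat, whose dimension is the rank of $X$. The line is \emph{regular} if this flat is unique. Regular lines form an open dense set, and a line parallel to a regular one inside its flat is regular. The endpoints of regular lines form an open subset of the visual boundary $\pl_\infty X$. Each of them determines continuously a Weyl chamber at infinity of $X'$. The chambers form a compact homogeneous space $\mc F$ of $G$, on which the stabilizer of any point of $X$ is already transitive. The two ends of a regular line determine \emph{opposite} chambers. By the Bruhat decomposition, the pairs of opposite chambers form an open $G$-orbit in $\mc F\times\mc F$, and the chambers opposite to a given one form an open dense subset of $\mc F$.

Busemann functions are smooth and convex, and have unit gradient. If $F$ is a flat and $\xi\in\pl_\infty F$, then a Busemann function of $\xi$ is affine on $F$, and its gradient is tangent to $F$ along $F$. Hence, if $\beta$ is a sum of such functions and $\pi_F$ is the nearest point projection onto $F$, convexity along the segment from $\pi_F(x)$ to $x$ gives
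\begin{equation}\label{e:projection}
\beta(\pi_F(x))\leq\beta(x),\qquad\forall x\in X.
\end{equation}

\begin{lemma}\label{l:persistence}
Let $\sigma$ be a regular line, $F$ its maximal flat, and $W$ a neighborhood of the identity in $G$. If $\xi^\pm\in\pl_\infty X$ are close enough to $\sigma(\pm\infty)$, there is $h\in W$ such that $\xi^-$ and $\xi^+$ both belong to $\pl_\infty(hF)$.
\end{lemma}

\begin{proof}
If $X$ is Euclidean, then $F=X$ and there is nothing to prove. Otherwise, let $c^\pm$ be the chambers of $\sigma(\pm\infty)$. The orbit of $(c^-,c^+)$ is open, so $W\cdot(c^-,c^+)$ is a neighborhood of $(c^-,c^+)$. The points $\xi^\pm$ are regular and their chambers are close to $c^\pm$. These chambers are thus equal to $hc^\pm$ for some $h\in W$, and they lie in the boundary of $hF$.
\end{proof}

\begin{lemma}\label{l:generic}
Assume that $X$ has no Euclidean factor. Let $b$ be a Busemann function and $F$ a maximal flat. There are $k\in G$, arbitrarily close to the identity, such that $b$ is bounded from below on every ray of $kF$.
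\end{lemma}

\begin{proof}
Let $\xi$ be the center of $b$, and $c_0$ a chamber whose closure contains $\xi$. Let $K\subset G$ be the stabilizer of a point of $F$. For each of the finitely many chambers $c$ of $F$, the map $K\to\mc F$, $k\mapsto kc$ is open. Therefore, for $k$ in an open dense subset of $K$, all the chambers of $kF$ are opposite to $c_0$.

For such a $k$, the endpoint $\eta$ of a ray of $kF$ lies in the closure of a chamber opposite to $c_0$. The two chambers bound a common maximal flat $F_1$. If we view $\xi$ and $\eta$ as unit vectors of $F_1$, then $\xi$ and $-\eta$ lie in the same closed Weyl chamber. In the absence of a Euclidean factor, any two vectors of a closed Weyl chamber have nonnegative scalar product. So $b$ has slope $-\langle\xi,\eta\rangle\geq0$ on the rays of $F_1$ that end at $\eta$. The given ray is at bounded distance from these, and $b$ is Lipschitz.
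\end{proof}

\subsection{Boundary and lens rigidity}
Let $B$ be a compact Riemannian manifold with strictly convex boundary. Its \emph{lens data} assign to each inward unit vector based on $\pl B$ the length and the exit vector of the corresponding maximal geodesic. We need the following special cases of \cite[Corollary~1.2 and Theorem~1.4]{SUV}.

\begin{theorem}[Stefanov-Uhlmann-Vasy]\label{t:SUV}
Let $(B,g_0)$ be a compact Riemannian manifold of dimension at least $3$ with strictly convex boundary, and let $\hat g$ be a metric on $B$ that is equal to $g_0$ near $\pl B$.
\begin{itemize}
\item[(i)] Assume that $(B,g_0)$ is simple and has no focal points, and that $\hat g$ and $g_0$ induce the same distance function on $\pl B\times\pl B$. Then $\psi^*\hat g=g_0$ for some diffeomorphism $\psi$ of $B$ that fixes $\pl B$ pointwise.
\item[(ii)] Let $f\in C^\infty(B)$ have no critical points and positive definite $g_0$-Hessian. Let $\min f<-a<\max f$, and set $B_a=\{f\geq-a\}$. Assume that the lens data of $\hat g$ and $g_0$ agree on a neighborhood of the set of vectors whose $g_0$-geodesic is tangent to a level set of $f$ at some point of $B_a$. Then there is a diffeomorphism $\psi$ from $B_a$ onto a subset of $B$ that fixes $\pl B\cap B_a$ pointwise and satisfies $\psi^*\hat g=g_0$.
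\end{itemize}
\end{theorem}

In (ii), the foliation of \cite{SUV} is given by $f-\max f$. In both cases, at an interior point of the part of $\pl B$ fixed by $\psi$, the differential $d\psi$ is the identity on the tangent space of $\pl B$ and preserves the inward unit normal. Therefore
\begin{equation}\label{e:dpsi}
d\psi=\mathrm{Id}\quad\mbox{at those points.}
\end{equation}

\section{Rigidity for compactly supported perturbations}

In this section we prove Theorem~\ref{t:compact}. Let $B=\{r\leq R\}$ be a ball of $g_0$ that contains $S$ in its interior. Since $g_0$ has no focal points, its spheres are strictly convex, and $(B,g_0)$ is simple.

\begin{lemma}\label{l:compact}
For all distinct $x,y\in\pl B$ we have $d_g(x,y)=d_0(x,y)$, and the geodesics of both metrics from $x$ to $y$ are contained in $B$.
\end{lemma}

\begin{proof}
Let $\gamma:\R\to X$ be the unit-speed $g$-geodesic with $\gamma(0)=x$ and $\gamma(\ell)=y$, where $\ell=d_g(x,y)$. Wherever $r\circ\gamma\geq R$, the curve $\gamma$ is locally a $g_0$-geodesic. By the strict convexity of the spheres, $r\circ\gamma$ has no local maximum with value $\geq R$. It follows that $\gamma^{-1}(B)=[0,\ell]$. The same holds for the line $\sigma$ through $x$ and $y$.

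We set $L=2R+1$. If $P$ is a flat plane with $P(0,0)\in B$, then $P^{-1}(B)\subset(-L,L)^2$. Applying Lemma~\ref{l:detour}(i) to a flat plane containing $\sigma$, with origin at $x$, we get $d_g(x,y)\geq d_0(x,y)$.

For the opposite inequality, let $p=\gamma(-T)$ and $q=\gamma(\ell+T)$ with $T$ large. The two ends of $\gamma$ are rays, so $d_0(p,x)=d_0(y,q)=T$. If the segment from $p$ to $q$ avoids $B$, then $d_g(p,q)\leq d_0(p,q)$. Otherwise, we choose a flat plane containing this segment, with origin at a point of the segment lying in $B$. Both $p$ and $q$ are at distance at least $T-2R$ from that point, and Lemma~\ref{l:detour}(ii) applies. In either case,
\[
2T+\ell=d_g(p,q)\leq d_0(p,q)+\frac{L^2}{T-2R-L}\leq 2T+d_0(x,y)+\frac{L^2}{T-2R-L}.
\]
Letting $T\to\infty$, we find $\ell\leq d_0(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:compact}]
By Lemma~\ref{l:compact}, $(B,g)$ and $(B,g_0)$ have the same boundary distance function. Theorem~\ref{t:SUV}(i) provides a diffeomorphism $\psi$ of $B$ with $\psi^*g=g_0$ that fixes $\pl B$. By \eqref{e:dpsi}, $\psi$ fixes the short geodesic arcs normal to $\pl B$, which are the same for the two metrics. So $\psi$ is the identity near $\pl B$, and we extend it by the identity to $X$.
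\end{proof}

\section{Scattering across an acute cone}\label{s:scattering}

In this section and the next, $X$ is a non-exceptional symmetric space and $S$ is contained in the acute cone \eqref{e:cone}. We set
\[
f=b+\tfrac{\delta}{2}\,\rho-c-2,\qquad\mbox{where }\rho=\sqrt{1+r^2}.
\]
Nonpositive curvature gives $\nabla^2(r^2/2)\geq g_0$, and thus $\nabla^2\rho\geq\rho^{-1}(g_0-d\rho^2)>0$. Moreover $|d\rho|<1=|db|$, the function $f$ tends to $-\infty$ along the rays that end at the center of $b$, and $f\leq-1-\delta r/2$ on $S$. Summing up,
\begin{gather}
\nabla^2f>0,\qquad df\neq0,\qquad \inf f=-\infty,\label{e:f1}\\
S\subset\{f<0\},\qquad S\cap\{f\geq-a\}\mbox{ is compact for every }a\in\R.\label{e:f2}
\end{gather}

\begin{definition}
A line $\sigma$ is \emph{escaping} if $f(\sigma(t))\to+\infty$ as $t\to\pm\infty$. An escaping line is \emph{undeflected} if there is a $g$-geodesic $\gamma_\sigma:\R\to X$ such that $\gamma_\sigma(t)=\sigma(t)$ for all large $|t|$.
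\end{definition}

By \eqref{e:f1}, a line is escaping if and only if $f\circ\sigma$ has a critical point. The geodesic $\gamma_\sigma$ is unique when it exists. It has the same parametrization as $\sigma$ at \emph{both} ends, so an undeflected line has no time delay. Our goal is the following statement.

\begin{proposition}\label{p:scattering}
Every escaping line is undeflected.
\end{proposition}

We say that a $g_0$-unit vector is \emph{free} if $f$ is positive and tends to $+\infty$ along the ray that it generates. Such a ray avoids $S$, so it is also a geodesic of $g$. By convexity, a vector is free if and only if there is $t_*>0$ such that, along its ray, $f$ is positive on $[0,t_*]$ and has positive derivative at $t_*$. Hence \emph{free vectors form an open set}.

A \emph{window} for a line $\sigma$ is a pair $t_1<t_2$ such that $-\dot\sigma(t_1)$ and $\dot\sigma(t_2)$ are free. A line is escaping if and only if it has a window, and a window for $\sigma$ is also a window for all nearby lines. In particular, escaping lines form an open set. Finally, we call a line \emph{good} if it is regular and contained in a flat plane on which $f$ is proper and bounded from below. Good lines are escaping. The next lemma is the only place where we use that $X$ is non-exceptional, apart from the resulting inequality $\dim X\geq3$.

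\begin{lemma}\label{l:good}
Good lines are dense in the set of escaping lines.
\end{lemma}

\begin{proof}
It is enough to approximate a regular escaping line $\sigma$. Let $F$ be its maximal flat.

Assume first that $\dim F\geq3$, and let $x=\sigma(t_0)$ be the point where $f\circ\sigma$ is minimal. There is a unit vector $e\in T_xF$ that is orthogonal to $\dot\sigma(t_0)$ and satisfies $df(e)=0$. On the plane of $F$ through $x$ spanned by $\dot\sigma(t_0)$ and $e$, the function $f$ is strictly convex and has a critical point. It therefore tends to $+\infty$ at infinity, and $\sigma$ itself is good.

In the remaining case, $\dim F=2$ and $X$ has no Euclidean factor. Let $k$ be given by Lemma~\ref{l:generic}. On each ray of $kF$, the function $b$ is bounded from below and $\rho\to+\infty$, so $f\to+\infty$. The sublevel sets of $f|_{kF}$ are closed, convex and contain no ray, hence they are compact. The line $k\sigma$ is thus good, and it can be taken arbitrarily close to $\sigma$.
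\end{proof}

\begin{lemma}\label{l:lower}
If $t_1<t_2$ is a window for the line $\sigma$, then
\begin{equation}\label{e:lower}
d_g(\sigma(t_1),\sigma(t_2))\geq t_2-t_1,
\end{equation}
with equality if and only if $\sigma$ is undeflected. In particular, undeflected lines form a closed subset of the set of escaping lines.
\end{lemma}

\begin{proof}
For a good line, \eqref{e:lower} follows from \eqref{e:f2} and Lemma~\ref{l:detour}(i), with $L$ large. It extends to all escaping lines by Lemma~\ref{l:good} and continuity.

If $\sigma$ is undeflected, then $\gamma_\sigma$ and $\sigma$ agree on $(-\infty,t_1]$ and on $[t_2,\infty)$, where both are $g$-geodesics. Since $\gamma_\sigma$ is minimizing, equality holds in \eqref{e:lower}.

Conversely, assume that equality holds. Let $\gamma$ be the curve obtained from $\sigma$ by replacing $\sigma|_{[t_1,t_2]}$ with the $g$-geodesic that has the same endpoints. It has unit speed for $g$. For $T$ large, $-T<T$ is a window for $\sigma$, and \eqref{e:lower} shows that $\gamma|_{[-T,T]}$ is minimizing for $g$. So $\gamma$ is a $g$-geodesic, and $\sigma$ is undeflected.

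The last assertion follows, because the same window can be used for all lines near a given one.
\end{proof}

We come to the comparison with two detours.

\begin{lemma}\label{l:open}
If $\sigma$ is good and undeflected, then all lines close enough to $\sigma$ are undeflected.
\end{lemma}

\begin{proof}
Let $P=P(t,s)$ be a flat plane as in the definition of a good line, with $P(t,0)=\sigma(t)$. It is contained in the maximal flat $F$ of $\sigma$. We fix $L>0$ such that $f\circ P>0$ outside $(-L,L)^2$. Then $-L<L$ is a window for $\sigma$, and
\begin{equation}\label{e:four}
\mbox{the four vectors }\ \pm\pl_tP(-L,L),\ \ \pm\pl_tP(-L,-L)\ \mbox{ are free.}
\end{equation}
By Lemma~\ref{l:lower}, it suffices to prove that
\begin{equation}\label{e:upper}
d_g(x,y)\leq d_0(x,y)
\end{equation}
for all $(x,y)$ close enough to $(\sigma(-L),\sigma(L))$. Below, all limits of points and vectors are taken as $(x,y)\to(\sigma(-L),\sigma(L))$, unless $T$ is mentioned.

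\vspace{5pt}

\noindent\emph{Step 1: the ends of the geodesic.} Let $\gamma:\R\to X$ be the unit-speed $g$-geodesic with $\gamma(0)=x$ and $\gamma(\ell)=y$, where $\ell=d_g(x,y)$. Since $\sigma$ is undeflected, the $g$-geodesic from $\sigma(-L)$ to $\sigma(L)$ is $\gamma_\sigma$. Therefore $\dot\gamma(0)\to\dot\sigma(-L)$ and $\dot\gamma(\ell)\to\dot\sigma(L)$. In particular, we may assume that $-\dot\gamma(0)$ and $\dot\gamma(\ell)$ are free. The two ends of $\gamma$ are then rays, and their endpoints $\xi^\pm\in\pl_\infty X$ converge to $\sigma(\pm\infty)$. The function
\[
\beta(z)=\lim_{T\to\infty}\Big(d_0(z,\gamma(-T))+d_0(z,\gamma(\ell+T))-2T\Big)
\]
is the sum of a Busemann function of $\xi^-$ and a Busemann function of $\xi^+$. Since $d_0(x,\gamma(-T))=T$ and $d_0(x,\gamma(\ell+T))\leq d_0(x,y)+T$, we have
\begin{equation}\label{e:betax}
\beta(x)\leq d_0(x,y).
\end{equation}

\vspace{5pt}

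\noindent\emph{Step 2: the two detours.} By Lemma~\ref{l:persistence}, we can choose $h\in G$, converging to the identity, such that $\xi^\pm$ lie in the boundary of the flat $F'=hF$. The point $x'=\pi_{F'}(x)$ converges to $\sigma(-L)=P(-L,0)$. Let $z_+$ and $z_-$ be the points of $F'$ obtained from $x'$ by the translations of $F'$ with vectors $+L\,h_*\pl_sP$ and $-L\,h_*\pl_sP$. Then $x'$ is the midpoint of $z_-$ and $z_+$, and $z_\pm\to P(-L,\pm L)$.

The four unit vectors that are based at $z_-$ or $z_+$ and point to $\xi^-$ or $\xi^+$ converge to those in \eqref{e:four}. So they are free when $(x,y)$ is close enough to $(\sigma(-L),\sigma(L))$. We now fix such a pair $(x,y)$, and let $z\in\{z_-,z_+\}$. As $T\to\infty$, the initial vectors of the segments from $z$ to $\gamma(-T)$ and to $\gamma(\ell+T)$ converge to two of these free vectors. For $T$ large, both segments therefore avoid $S$. Since $\gamma$ is minimizing,
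\[
2T+\ell=d_g(\gamma(-T),\gamma(\ell+T))\leq d_0(z,\gamma(-T))+d_0(z,\gamma(\ell+T)).
\]
Letting $T\to\infty$, we obtain
\begin{equation}\label{e:betaz}
\ell\leq\beta(z_-),\qquad \ell\leq\beta(z_+).
\end{equation}

\vspace{5pt}

\noindent\emph{Step 3: averaging.} The function $\beta$ is affine on $F'$. Using in turn \eqref{e:betaz}, \eqref{e:projection} and \eqref{e:betax}, we get
\[
d_g(x,y)=\ell\leq\frac{\beta(z_-)+\beta(z_+)}{2}=\beta(x')\leq\beta(x)\leq d_0(x,y),
\]
which is \eqref{e:upper}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:scattering}]
Let $\sigma=P(\cdot,0)$ be a good line, with $P$ as in the definition. All the parallel lines $P(\cdot,s)$ are good. The set of those $s\in\R$ for which $P(\cdot,s)$ is undeflected is closed by Lemma~\ref{l:lower}, and open by Lemma~\ref{l:open}. It contains all large $s$, for which the line avoids $S$. Hence it is the whole of $\R$, and $\sigma$ is undeflected. The general case follows from Lemma~\ref{l:good} and the last assertion of Lemma~\ref{l:lower}.
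\end{proof}

\section{Construction of the isometry}

We keep the assumptions of Section~\ref{s:scattering}, and prove the first assertion of Theorem~\ref{t:main}. For $x\in X$, let $\Lambda_x$ be the set of lines $\sigma$ with $\sigma(0)=x$ and $df(\dot\sigma(0))=0$. These lines are escaping and contained in $\{f\geq f(x)\}$. By Proposition~\ref{p:scattering}, each of them has an associated $g$-geodesic $\gamma_\sigma$.

\begin{proposition}\label{p:isometry}
The point $\Psi(x):=\gamma_\sigma(0)$ does not depend on the choice of $\sigma\in\Lambda_x$. The map $\Psi:X\to X$ is smooth and satisfies $\Psi^*g=g_0$.
\end{proposition}

\begin{proof}
It is enough to prove this near a given point $x_0$. We fix $a$ with $f(x_0)>-a$, and denote by $\mc L$ the set of escaping lines along which $\min f>-a-1$. This is an open set of lines.

\vspace{5pt}

\noindent\emph{Step 1: reduction to a compact perturbation.} By \eqref{e:f2}, the set $S_a=S\cap\{f\geq-a-1\}$ is compact. Since $g$ is complete, so is
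\[
K=\big\{x\in X\ \big|\ d_g(x,S_a)\leq\diam_{g_0}(S_a)\big\},
\]
where $K=\varnothing$ if $S_a=\varnothing$. Let $\sigma\in\mc L$. If $\sigma$ avoids $S$, then $\gamma_\sigma=\sigma$. Otherwise, let $t_1\leq t_2$ be the first and last times at which $\sigma$ meets $S$. Then $\gamma_\sigma=\sigma$ outside $(t_1,t_2)$. The points $\sigma(t_1)$ and $\sigma(t_2)$ belong to $S_a$, so $t_2-t_1\leq\diam_{g_0}(S_a)$ and $\gamma_\sigma([t_1,t_2])\subset K$. In both cases,
\begin{equation}\label{e:confined}
\gamma_\sigma(\R)\subset K\cup(X\setminus S),\qquad\forall\sigma\in\mc L.
\end{equation}
We choose a compactly supported smooth function $\chi:X\to[0,1]$ that is equal to $1$ near $K$, and set $\hat g=\chi g+(1-\chi)g_0$. This metric agrees with $g$ on a neighborhood of $K\cup(X\setminus S)$. By \eqref{e:confined}, $\gamma_\sigma$ is a geodesic of $\hat g$ for every $\sigma\in\mc L$.

\vspace{5pt}

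\noindent\emph{Step 2: the lens data.} Let $B$ be a closed ball of $g_0$ whose interior contains $x_0$, the support of $\chi$, and a point where $f<-a$. Its boundary is strictly convex, and $\hat g=g_0$ near $\pl B$. Suppose that $\sigma\in\mc L$ meets $B$, and write $\sigma^{-1}(B)=[t_-,t_+]$. By Step~1, $\gamma_\sigma$ can differ from $\sigma$ only on a compact subinterval of $(t_-,t_+)$, on which it stays in $K$. So $\gamma_\sigma|_{[t_-,t_+]}$ is the maximal geodesic of $(B,\hat g)$ with initial vector $\dot\sigma(t_-)$, and its exit vector is $\dot\sigma(t_+)$.

The lens data of $\hat g$ and $g_0$ thus agree on the open set of vectors that generate lines of $\mc L$. Every line tangent to a level set of $f$ at a point of $B_a=B\cap\{f\geq-a\}$ belongs to $\mc L$. By \eqref{e:f1}, Theorem~\ref{t:SUV}(ii) applies, and gives $\psi:B_a\to B$ with $\psi^*\hat g=g_0$.

\vspace{5pt}

\noindent\emph{Step 3: identification of $\psi$.} Let $x$ be a point in the interior of $B$ with $f(x)>-a$. Let $\sigma\in\Lambda_x$, and let $t_-<0$ be the time at which $\sigma$ enters $B$. We have $f>-a$ along $\sigma$. Hence $\psi\circ\sigma|_{[t_-,0]}$ is defined, and it is a geodesic of $\hat g$. By \eqref{e:dpsi}, its initial vector is $\dot\sigma(t_-)$, so it coincides with $\gamma_\sigma$. In particular
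\[
\gamma_\sigma(0)=\psi(x),
\]
for every $\sigma\in\Lambda_x$. This shows that $\Psi$ is well defined and equal to $\psi$ near $x_0$. By \eqref{e:confined}, the metrics $\hat g$ and $g$ agree at $\psi(x)$. Therefore $\Psi^*g=g_0$ near $x_0$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{t:main}]
The map $\Psi:(X,g_0)\to(X,g)$ is a local isometry defined on a complete manifold, so it is a covering map. Since $X$ is simply connected, $\Psi$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:euclid}]
Let $C\subset\R^n$ be closed, convex and without lines. Its recession cone is closed and pointed, so there are a unit vector $u$ and $\delta\in(0,1/2]$ such that $\langle u,w\rangle\geq2\delta|w|$ for all $w$ in that cone. Every limit direction of an unbounded sequence of $C$ belongs to the recession cone. Hence there is $c\in\R$ such that $-\langle u,x\rangle\leq c-\delta|x|$ on $C$. This means that $C$ is contained in an acute cone. For $n\geq3$ the space $\R^n$ is non-exceptional, and Theorem~\ref{t:main} applies.
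\end{proof}

\section{The exceptional spaces}\label{s:exceptional}

A metric of nonpositive curvature has no conjugate points, so the following proposition completes the proof of Theorem~\ref{t:main}.

\begin{proposition}\label{p:exceptional}
Every exceptional space carries a complete metric of nonpositive curvature that is equal to $g_0$ outside an acute cone and is not isometric to $g_0$.
\end{proposition}

\begin{proof}
If $X$ has rank one, its curvature is negative. Any $C^2$-small compactly supported perturbation with non-constant scalar curvature has the required properties, since every compact set lies in an acute cone.

Assume now that $X=\R_t\times Y$, with $Y$ of rank one. Let $r_Y$ be the distance from a point of $Y$, and $\rho_Y=(1+r_Y^2)^{1/2}$. For a small $\eps>0$, we choose a smooth function $U:\R\to\R$ that vanishes on $(-\infty,0]$, is not identically zero, and satisfies $0\leq U'\leq\eps$ and $0\leq U''\leq\eps$. We set
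\[
g=dt^2+e^{2u}g_Y,\qquad u(t,y)=U(t-\rho_Y(y)).
\]
This metric is complete, because $g\geq g_0$. It is equal to $g_0$ outside $\{t\geq r_Y\}$, and this set is contained in the acute cone $\{-t\leq-r/\sqrt2\}$.

If $Y=\R$, the curvature of $g$ is $-U''-(U')^2$. It is nonpositive and not identically zero.

Otherwise, $Y$ has curvature at most $-\kappa<0$, and $A=\sup\|\nabla^2\rho_Y\|$ is finite. The slices $\{t\}\times Y$ are umbilic, with principal curvature $\pl_tu=U'$. Let $E_1,E_2$ be $g$-orthonormal vectors tangent to a slice. The Riccati equation and the Codazzi equation give
\[
\sec(\pl_t,E_2)=-U''-(U')^2,\qquad
|R(\pl_t,E_2,E_2,E_1)|=|E_1(\pl_tu)|\leq e^{-u}U''.
\]
On a slice we have $\nabla^2u=U''d\rho_Y^2-U'\nabla^2\rho_Y\geq-A\eps\,g_Y$. The Gauss equation and the formula for the curvature of a conformal metric then give
\[
\sec(E_1,E_2)\leq-e^{-2u}(\kappa-2A\eps).
\]
Every tangent plane is spanned by $\cos\theta\,\pl_t+\sin\theta\,E_1$ and $E_2$, for some $\theta$, $E_1$ and $E_2$. Since
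\[
2|\cos\theta\sin\theta|\,e^{-u}U''\leq\tfrac12U''\cos^2\theta+2\eps\, e^{-2u}\sin^2\theta,
\]
the sectional curvature of that plane is at most
\[
-\tfrac12U''\cos^2\theta-e^{-2u}(\kappa-2A\eps-2\eps)\sin^2\theta.
\]
For $\eps$ small this is nonpositive, and it is negative for all planes at the points where $U''>0$. On the other hand, $g_0$ has planes of zero curvature at every point. So $g$ is not isometric to $g_0$.
\end{proof}

\begin{remark}
With the same function $U$, the warped product $dt^2+e^{2U(t)}(dy_1^2+\dots+dy_{n-1}^2)$ on $\R^n$ is complete, nonpositively curved, non-flat, and Euclidean on $\{t\leq0\}$. Hence the convex set in Corollary~\ref{c:euclid} cannot be a half-space. The case $Y=\R$ of Proposition~\ref{p:exceptional} shows that the assumption $n\geq3$ is necessary as well.
\end{remark}

\end{document}
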